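\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IF}{\mathbb F}
\newcommand{\IH}{\mathbb H}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\bfK}{\mathbf K}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\NK}{N\!K}
\newcommand{\calfin}{\mathcal{FIN}}
\newcommand{\eub}[1]{\underline{E}#1}
\newcommand{\edub}[1]{\underline{\underline{E}}#1}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{On the dimension of Weyl groups of cyclic subgroups and of groups with periodic cohomology}
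\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a group $G$ act properly on a finite-dimensional complex with finitely generated homology. We prove that $G$ has finite cohomological dimension if it is torsion-free, and that it has a finite-dimensional classifying space for proper actions if its finite subgroups have bounded order or if it is of type $\FP_\infty$. This proves Talelli's conjecture on torsion-free groups with periodic cohomology, where periodicity is given by a cup product. It also bounds the dimension of Weyl groups that govern the Nil-terms in the $K$- and $L$-theory of group rings. We deduce that every group of type $\FP$ has finitely generated center, and that Burghelea's conjecture holds for all residually finite groups of finite cohomological dimension.
\\[2mm]
Key words: Periodic cohomology, classifying spaces for families, algebraic $K$-theory of group rings, cyclic homology.\\
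Mathematics Subject Classification 2020: 20J06, 55R35, 19D35, 19D55, 57S30.
\end{abstract}

\section*{Introduction}

This paper bounds the dimension of the groups that control the Nil-terms in the algebraic $K$- and $L$-theory of group rings and, more generally, of groups that act properly on a finite-dimensional complex with finitely generated homology.

The Farrell-Jones Conjecture~\cite{FJ} identifies $K_n(RG)$ with $H_n^G(\edub G;\bfK_R)$, where $\edub G$ is the classifying space for the family of virtually cyclic subgroups, and it makes a similar prediction for $L$-theory. L\"uck and Rosenthal~\cite{LR} evaluate these groups for hyperbolic groups and for certain virtually abelian groups. They split off the homology of the classifying space $\eub G$ for proper actions and, using a theorem of L\"uck-Weiermann~\cite{LW}, write the remainder as a sum
\[
\bigoplus_V H_n^{N_GV}\bigl(\eub{N_GV}\to p_V^*\eub{W_GV};\bfK_R\bigr)
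\]
over suitable infinite virtually cyclic subgroups $V$. Here $p_V\colon N_GV\to W_GV=N_GV/V$ is the projection onto the Weyl group. Their Weyl groups are finite or virtually abelian, so small models for $\eub{W_GV}$ are at hand.

For other groups this step is a real obstacle. Suppose that $BG$ is a finite complex, that $C\subseteq G$ is infinite cyclic and that $W_GC$ is torsion-free. Even then it has not been known whether $W_GC$ has finite cohomological dimension. What one sees is that $W_GC$ acts freely on $EG/C$, a finite-dimensional complex with the homotopy type of a circle. So the question is a case of Talelli's conjecture~\cite{MT,Tal,Pet} that a torsion-free group acting freely on a finite-dimensional homotopy sphere has finite cohomological dimension. The same quotients are the subject of Burghelea's conjecture on the cyclic homology of group rings~\cite{Bur}.

We prove this conjecture of Talelli, with the sphere replaced by any complex with finitely generated homology. We also treat groups with bounded torsion, and we show that torsion is automatically bounded for groups of type $\FP_\infty$. Earlier results of this kind assume that the group lies in Kropholler's class $\mathbf H\mathfrak F$, so that one can argue by induction over subgroups (see Mislin-Talelli~\cite{MT} and Petrosyan~\cite{Pet}). No structural hypothesis on the group is made here.

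The main new ingredient is that an iterate of the Frobenius map into a derived symmetric power is equivariantly null-homotopic (Lemma~\ref{lem:Frobenius}). This settles the problem with coefficients in $\IF_p$. A divisibility argument carries the result over to $\IQ$, provided that some prime is not the order of an element. For groups of type $\FP_\infty$ we reach $\IQ$ in a different way. We construct a resolution that is carried by short paths in the Cayley graph, and we use that such paths carry no real cohomology in high degrees. As we understand it, a vanishing principle of the latter kind underlies the recent proof of the Bass trace conjecture~\cite{OAI}. We claim no originality for the principle, but we prove the version that we need.

Section~\ref{sec:statements} lists the theorems and compares them with earlier work. Section~\ref{sec:background} collects the results that we quote, and Section~\ref{sec:proofs} is devoted to the proofs.

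\tableofcontents

\section{Statement of Results}\label{sec:statements}

All groups are discrete. A $G$-$CW$-complex is \emph{proper} if its isotropy groups are finite. We write $\cd_RG$ for the cohomological dimension of $G$ over $R$, and $\cd G=\cd_\IZ G$. Homology has integer coefficients unless others are indicated.

\subsection{Actions on complexes with finitely generated homology}

\begin{theorem}[Main Theorem]\label{the:main}
Let $Y$ be a non-empty proper $G$-$CW$-complex of finite dimension $d$ such that $H_*(Y)$ is a finitely generated abelian group.
\begin{enumerate}
\item If $G$ is torsion-free, then $\cd G\le d+1$. If in addition the highest non-zero homology group $H_t(Y)$ is torsion-free, then $\cd G\le d-t$.
\item If all finite subgroups of $G$ have order at most $b$, then $\eub G$ has a model of dimension at most $\max\{3,d+1\}+(d+2)\log_2b$.
\item If $G$ is of type $\FP_\infty$, then its finite subgroups have bounded order, and so $\eub G$ has a finite-dimensional model. This applies whenever $Y/G$ is compact.
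\end{enumerate}
\end{theorem}

Some condition on the homology is needed, since every group acts freely on a graph. Over $\IQ$ we can allow much more torsion.

\begin{theorem}[Rational dimension]\label{the:rational}
Let $G$ and $Y$ be as in Theorem~\ref{the:main}, and let $t$ be the largest integer with $H_t(Y;\IQ)\ne0$. Then $\cd_\IQ G\le d-t$ in each of the following cases:
\begin{enumerate}
\item there is a prime $p$ such that $G$ has no element of order $p$;
\item $G$ is of type $\FP_\infty$.
\end{enumerate}
\end{theorem}

\subsection{Groups with periodic cohomology}

Following Adem-Smith~\cite{AS}, we say that $G$ has \emph{periodic cohomology} if there are an integer $j_0$ and a class $u\in H^q(G;\IZ)$, $q>0$, such that
\[
u\cup-\colon H^j(G;M)\to H^{j+q}(G;M)
\]
is bijective for all $j\ge j_0$ and all $\IZ G$-modules $M$. They show that this holds if and only if there is a finite-dimensional free $G$-$CW$-complex that is homotopy equivalent to a sphere. For countable $G$ it is also equivalent to the existence of a free proper action on some $S^m\times\IR^n$.

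\begin{theorem}[Periodic cohomology]\label{the:periodic}
Let $G$ have periodic cohomology. If $G$ is torsion-free, then $\cd G<\infty$. If the finite subgroups of $G$ have bounded order, or if $G$ is of type $\FP_\infty$, then $\eub G$ has a finite-dimensional model.
\end{theorem}

\begin{example}[Space forms]
Let $M$ be a closed orientable manifold, and let $G$ act freely and properly on $M\times\IR^n$. If $G$ is torsion-free, then $\cd G\le n$ by Theorem~\ref{the:main}~(i). If the action is cocompact, then $\eub G$ has a finite-dimensional model by Theorem~\ref{the:main}~(iii). One cannot conclude that the virtual cohomological dimension is finite, even when $M$ is a sphere (see Farrell-Stark~\cite{FS}).
\end{example}

\begin{remark}
It was known that periodic cohomology gives a uniform bound on the dimensions of those subgroups whose dimension is finite~\cite{Pet}. By examples of Fournier-Facio and Sun~\cite{FFS}, such a bound alone does not force a torsion-free group to have finite dimension.
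\end{remark}

\subsection{Quotients and centers}

The classical formulas for the dimension of an extension assume that the quotient has finite dimension (see Bieri~\cite{Bie}). The next result shows that this is often automatic.

\begin{theorem}[Quotients]\label{the:quotients}
Consider an extension $1\to N\to G\to Q\to1$. Suppose that $\eub G$ has a finite-dimensional model and that $H_*(\eub N/N)$ is finitely generated. (The second condition holds if $N$ is of type $\FP$.)
\begin{enumerate}
\item If $Q$ is torsion-free, then $\cd Q<\infty$.
\item If the finite subgroups of $Q$ have bounded order, then $\eub Q$ has a finite-dimensional model.
\item If $G$ and $N$ are of type $\FP_\infty$, then the finite subgroups of $Q$ have bounded order.
\end{enumerate}
\end{theorem}

\begin{theorem}[Centers]\label{the:center}
Let $G$ be a group of type $\FP_\infty$ with a finite-dimensional model for $\eub G$, for example a group of type $\FP$. Then the center $Z$ of $G$ is finitely generated, and $\eub{(G/Z)}$ has a finite-dimensional model.
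\end{theorem}

To our knowledge this is new even for fundamental groups of closed aspherical manifolds. Type $\FP_\infty$ cannot be weakened to type $\FP_n$ for any $n$, because the groups of Abels-Brown~\cite{AB} have center $\IZ[1/p]$.

\subsection{Virtually cyclic subgroups and $K$-theory}

The \emph{commensurator} $N_G[V]$ of an infinite virtually cyclic subgroup $V$ consists of the elements $g\in G$ for which $gVg^{-1}\cap V$ is infinite.

\begin{theorem}[The dimension of $\edub G$]\label{the:vcyc}
Let $G$ have a $d$-dimensional model for $\eub G$.
\begin{enumerate}
\item If every infinite virtually cyclic subgroup lies in a unique maximal one, then $\edub G$ has a model of dimension at most $\max\{3,d+1\}$.
\item Suppose that there is an integer $b$ with the following property. Every infinite virtually cyclic subgroup is commensurable with a subgroup $V$ such that $N_G[V]=N_GV$ and all finite subgroups of $W_GV$ have order at most $b$. Then $\edub G$ has a finite-dimensional model.
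\end{enumerate}
\end{theorem}

L\"uck and Weiermann~\cite{LW} ask for which groups the minimal dimension of $\edub G$ exceeds that of $\eub G$ by at most one. Some hypothesis is necessary by Degrijse-Petrosyan~\cite{DePe}. The point of Theorem~\ref{the:vcyc} is that nothing is assumed about the dimension of the Weyl groups.

\begin{theorem}[$K$-theory]\label{the:K}
Let $G$ have a $d$-dimensional model for $BG$, and suppose that each non-trivial element lies in a unique maximal cyclic subgroup. Let $\mathcal M$ be a set of representatives for the conjugacy classes of maximal infinite cyclic subgroups. If the $K$-theoretic Farrell-Jones Conjecture holds for $G$ and the ring $R$, then
\[
K_n(RG)\cong H_n\bigl(BG;\bfK(R)\bigr)\oplus\bigoplus_{C\in\mathcal M}\mathcal N_n(C),
\]
and for each $C$ there is a spectral sequence
\[
E^2_{i,j}=H_i\bigl(W_GC;\NK_j(R)\oplus\NK_j(R)\bigr)\Longrightarrow\mathcal N_{i+j}(C)
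\]
that is concentrated in the columns $0\le i\le d-1$. In particular $K_n(RG)\cong H_n(BG;\bfK(R))$ if the Bass Nil-groups $\NK_j(R)$ vanish for $n-d<j\le n$.
\end{theorem}

The two extremes are computed in~\cite{LR}. For a torsion-free hyperbolic group only the column $i=0$ occurs, and for $\IZ^d$ all $d$ columns contribute.

\subsection{Cyclic homology}

Let $G$ be torsion-free, and let $Z_G(g)$ be the centralizer of $g\in G$. Burghelea~\cite{Bur} showed that
\begin{equation}\label{eq:Burghelea}
HC_n(\IQ G)\cong\bigoplus_{i\ge0}H_{n-2i}(G;\IQ)\oplus\bigoplus_{(g)\ne(1)}H_n\bigl(Z_G(g)/\langle g\rangle;\IQ\bigr).
\end{equation}
He conjectured that the second sum does not contribute to periodic cyclic homology if $BG$ is a finite complex. This has been verified for various classes of groups, among them solvable groups and linear groups in characteristic zero (see Eckmann~\cite{Eck} and Engel-Marcinkowski~\cite{EM}).

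\begin{theorem}[Burghelea's conjecture]\label{the:Burghelea}
Let $G$ have a $d$-dimensional model for $BG$, and let $1\ne g\in G$. Then $\cd_\IQ\bigl(Z_G(g)/\langle g\rangle\bigr)\le d-1$ in each of the following cases:
\begin{enumerate}
\item there is a prime $p$ such that $g$ has no $p$-th root in $G$;
\item $g$ has non-trivial image in some finite quotient of $Z_G(g)$;
\item $Z_G(g)$ is of type $\FP$.
\end{enumerate}
If every $g\ne1$ satisfies one of these conditions, for instance if $G$ is residually finite, then $HP_n(\IQ G)\cong\bigoplus_{i\in\IZ}H_{n+2i}(G;\IQ)$.
\end{theorem}

Case (iii) covers all central elements of fundamental groups of closed aspherical manifolds. This is the ``central part'' of Burghelea's conjecture, which is a hypothesis of the vanishing theorem for tautological classes in~\cite{HLLR}.

\begin{remark}[What is not proved]
We do not bound $\cd_\IQ G$ when $G$ is not of type $\FP_\infty$ and every subgroup of finite index contains elements of all prime orders. For this reason we do not obtain Burghelea's conjecture for all groups. We also do not construct $\eub G$ in the presence of unbounded torsion. Finally, Talelli considers a formally weaker notion of periodicity, in which the isomorphisms need not come from a cup product, and we make no claim about it.
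\end{remark}

\section{Background}\label{sec:background}

\subsection{Proper actions}

Let $R$ be a field or $\IZ$. Tensor products of $RG$-modules are taken over $R$ and carry the diagonal action. Call an $RG$-module \emph{$\calfin$-projective} if it is projective over $RH$ for every finite subgroup $H$. Call it \emph{proper} if it has an $R$-basis that $G$ permutes up to sign, with finite stabilizers. A proper module is a direct sum of modules induced from finite subgroups. Hence its tensor product with a $\calfin$-projective module is projective. The cellular chain modules of a proper $G$-$CW$-complex are proper.

The following criterion is due to L\"uck~\cite[Theorem~1.10]{Lue}, who refined an argument of Kropholler-Mislin~\cite{KM}.

\begin{theorem}\label{the:Lueck}
Suppose that every strictly increasing chain $H_0\subset\dots\subset H_j$ of finite subgroups of $G$ has $j\le l$. Suppose also that, for each finite subgroup $H$, every $\calfin$-projective $\IZ[W_GH]$-module has projective dimension at most $n$. Then $\eub G$ has a model of dimension at most $\max\{3,n\}+l(n+1)$.
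\end{theorem}

\begin{theorem}[{Kropholler~\cite[Section~5]{Kro}}]\label{the:Kropholler}
If $G$ is of type $\FP_\infty$ and $\cd_\IQ G<\infty$, then the finite subgroups of $G$ have bounded order.
\end{theorem}

We need one consequence of Smith theory (see~\cite[Chapter~III]{Bre}). Let $H$ be finite and let $Y$ be a finite-dimensional $H$-$CW$-complex. If $H_*(Y;\IF_p)$ is finite, then so is $H_*(Y/H;\IF_p)$. The case $|H|=p$ follows from the Smith sequences, the case of a $p$-group by induction, and the general case by transfer to a Sylow subgroup.

\subsection{The L\"uck-Weiermann pushout}

Suppose that each commensurability class of infinite virtually cyclic subgroups of $G$ contains a subgroup $V$ with $N_G[V]=N_GV$. Choose one such $V$ for each conjugacy class of commensurability classes. By~\cite[Theorem~2.3]{LW} there is a $G$-homotopy pushout
\begin{equation}\label{eq:LW}
\begin{CD}
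\coprod_VG\times_{N_GV}\eub{N_GV}@>>>\eub G\\
@VVV@VVV\\
\coprod_VG\times_{N_GV}p_V^*\eub{W_GV}@>>>\edub G.
\end{CD}
\end{equation}

\subsection{Derived symmetric powers}

Let $k=\IF_p$. The Dold-Kan correspondence identifies the homotopy category of simplicial $kG$-modules with the full subcategory $D_{\ge0}(kG)$ of the derived category $D(kG)$. It sends a non-negative chain complex $B$ to the simplicial module $\Gamma B$ with
\[
(\Gamma B)_n=\bigoplus_{[n]\twoheadrightarrow[j]}B_j ,
\]
on which the degeneracy operators act by precomposing the indexing surjections.

A weak equivalence of simplicial vector spaces is a simplicial homotopy equivalence. Therefore the symmetric power $\Sym^r$, applied in each degree, preserves weak equivalences and defines a non-additive endofunctor of $D_{\ge0}(kG)$ (see Dold-Puppe~\cite{DP}). The map $x\mapsto x^{p^m}$ is linear over $k$, so it gives a natural transformation
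\[
\varphi^m_B\colon B\to\Sym^{p^m}B .
\]

\subsection{The local lemma}

We use the Lov\'asz Local Lemma in the following invariant form (see Moser-Tardos~\cite{MoT} and Bernshteyn~\cite{Ber}).

\begin{theorem}\label{the:LLL}
Let $G$ be a countable group, let $I$ be an interval with a Borel probability measure, and give $I^G$ the product measure $\Pr$ and the shift action. Let $A\subseteq I^G$ be a Borel set that depends only on the coordinates in a finite set $D\subseteq G$. If $3\Pr(A)\,|DD^{-1}|\le1$, then there is a $G$-invariant probability measure on $I^G$ for which all translates of $A$ are null sets.
\end{theorem}

The measure is the law of the output of the Moser-Tardos algorithm, run as follows. In each round, the translates of $A$ that currently occur receive independent random priorities. The coordinates of such a translate are resampled if it has the highest priority among those that share a coordinate with it. The witness tree estimate of~\cite{MoT} shows that each translate is almost surely resampled only finitely often. So the configuration converges, the limit avoids all translates, and its law is invariant.

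\section{Proofs of Results}\label{sec:proofs}

For a non-empty $G$-$CW$-complex $Y$, let $B(Y;R)$ be the mapping cone of the augmentation $C_*(Y;R)\to R$. It is $R$ in degree $0$ and $C_{j-1}(Y;R)$ in degree $j\ge1$. Its $j$-th homology group is $\widetilde H_{j-1}(Y;R)$, which vanishes for $j=0$.

\subsection{From finiteness to a uniform bound}

The following standard argument shows that only the finiteness of the dimensions is at issue.

\begin{lemma}\label{lem:bound}
Let $R$ be a field or $\IZ$, and let $Y$ be a non-empty proper $G$-$CW$-complex of dimension $d$. Suppose that the highest non-zero homology group $H_t(Y;R)$ is finitely generated and free over $R$. If a $\calfin$-projective $RG$-module $M\ne0$ has finite projective dimension $s$, then $s\le d-t$.
\end{lemma}

\begin{proof}
Put $H_j=H_j(Y;R)$. Since $M$ is $R$-projective, every $RG$-module $U$ gives a spectral sequence
\[
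E_2^{i,j}=\Ext^i_{RG}(M\otimes H_j,U)\Longrightarrow H^{i+j}\Hom_{RG}\bigl(M\otimes C_*(Y;R),U\bigr).
\]
Here $M\otimes C_*(Y;R)$ is a complex of projective modules, and the target vanishes above degree $d$. Tensoring a projective resolution of $M$ with $H_j$ shows that $M\otimes H_j$ has projective dimension at most $s+1$. So $E_2^{i,j}=0$ if $i>s+1$ or $j>t$, and hence $E_2^{s,t}=E_\infty^{s,t}$.

Choose $U_0$ with $\Ext^s_{RG}(M,U_0)\ne0$ and put $U=H_t\otimes U_0$. The trace gives a surjection $\Hom_R(H_t,U)\to U_0$, and $\Ext^s_{RG}(M,-)$ is right exact. Therefore $E_2^{s,t}=\Ext^s_{RG}(M,\Hom_R(H_t,U))$ is non-zero, and $s+t\le d$.
\end{proof}

\subsection{Coefficients in $\IF_p$}

In this subsection $k=\IF_p$. The proof of the next lemma starts from the well-known fact that Frobenius kills the higher homotopy groups of a simplicial commutative $\IF_p$-algebra (see~\cite[Section~11]{BS}).

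\begin{lemma}\label{lem:Frobenius}
Let $B$ be a simplicial $kG$-module such that $\pi_jB=0$ unless $1\le j\le m$, and such that $G$ acts trivially on each $\pi_jB$. Then $\varphi^m_B\colon B\to\Sym^{p^m}B$ is zero in $D(kG)$.
\end{lemma}

\begin{proof}
First let $T$ be a simplicial vector space with $\pi_0T=0$. A class in $\pi_jT$, $j\ge1$, is represented by a pointed map $x\colon S^j=\Delta^j/\partial\Delta^j\to T$. The map $x^p\colon S^j\to\Sym^pT$ factors through the diagonal $S^j\to(S^j)^{\wedge p}$, whose target is $j$-connected. So $\varphi^1_T$ vanishes on homotopy groups. Since $k$ is a field, $\varphi^1_T$ is null-homotopic. If $T$ is given the trivial $G$-action, then the null-homotopy is equivariant.

We now use induction on $m$. For $m=0$ the object $B$ is zero. For $m\ge1$ consider the Postnikov triangle
\[
T\xrightarrow{\ \iota\ }B\xrightarrow{\ \tau\ }B'\longrightarrow T[1],
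\]
where $T=(\pi_mB)[m]$ and the homotopy of $B'$ lies in degrees $1,\dots,m-1$. The action on $T$ is trivial, so
\[
\varphi^1_B\circ\iota=\Sym^p(\iota)\circ\varphi^1_T=0 .
\]
Hence $\varphi^1_B=f\circ\tau$ for some morphism $f\colon B'\to\Sym^pB$ in $D_{\ge0}(kG)$. Let $\mu\colon\Sym^{p^{m-1}}\Sym^pB\to\Sym^{p^m}B$ be multiplication. Naturality of $\varphi^{m-1}$ with respect to $f$ gives
\[
\varphi^m_B=\mu\circ\varphi^{m-1}_{\Sym^pB}\circ f\circ\tau
=\mu\circ\Sym^{p^{m-1}}(f)\circ\varphi^{m-1}_{B'}\circ\tau .
\]
This is zero by the induction hypothesis for $B'$.
\end{proof}

\begin{theorem}\label{the:modp}
Let $Y$ be a non-empty proper $G$-$CW$-complex of dimension $d$ such that $H_*(Y;\IF_p)$ is finite. Then every $\calfin$-projective $\IF_pG$-module has projective dimension at most $d$.
\end{theorem}

\begin{proof}
We show that the trivial module $k$ is a retract in $D(kG)$ of a bounded complex $X$ of proper modules. This suffices. Indeed, a $\calfin$-projective module $M$ is then a retract of the bounded complex of projective modules $M\otimes X$. So it has finite projective dimension, and Lemma~\ref{lem:bound} applies.

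Suppose first that $G$ acts trivially on $H_*(Y;k)$. Put $B=\Gamma B(Y;k)$, $m=d+1$ and $r=p^m$. In simplicial degree $n$, a basis of $B$ consists of one $G$-fixed element $e$ and of the pairs formed by a surjection $[n]\to[j]$ with $1\le j\le m$ and a $(j-1)$-cell of $Y$. The group $G$ permutes these pairs with finite stabilizers. The elements $e$ span a constant simplicial submodule $k\subseteq B$, and the elements $e^r$ span a constant simplicial submodule $k\subseteq\Sym^rB$.

Let $X'$ be the normalized chain complex of $(\Sym^rB)/k$. The degeneracy operators send monomials to monomials. So a basis of $X'_n$ is given by the non-degenerate monomials of degree $r$ other than $e^r$. The stabilizer of such a monomial permutes its finitely many factors different from $e$. There is at least one such factor, and hence the stabilizer is finite. Moreover, a surjection $[n]\to[j]$ has $j\le m$ jumps, and a monomial is degenerate unless each of the $n$ possible jumps occurs in one of its factors. Thus $X'_n=0$ for $n>rm$, and $X'$ is a bounded complex of proper modules.

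The inclusion $k\to\Sym^rB$ is the composite of $k\to B$ with $\varphi^m_B$. It is therefore zero in $D(kG)$ by Lemma~\ref{lem:Frobenius}. The triangle $X'[-1]\to k\to\Sym^rB\to X'$ shows that $k$ is a retract of $X=X'[-1]$.

In general the kernel $G_0$ of the action on $H_*(Y;k)$ has finite index, and we adapt Serre's argument for finite extensions~\cite{Ser}. By the case already treated, $k$ is a retract in $D(kG_0)$ of a bounded complex $X_0$ of proper $kG_0$-modules. Tensor induction $X_0\mapsto\bigotimes_{G/G_0}X_0$ preserves quasi-isomorphisms, so it is a functor $D(kG_0)\to D(kG)$. It sends $k$ to $k$ and $X_0$ to a bounded complex $X$. The tensor products of basis elements form a basis of $X$ that $G$ permutes up to sign. Each stabilizer meets $G_0$ in a finite group and so is finite. Hence $X$ is as required.
\end{proof}

\subsection{From one prime to the rationals}

\begin{proof}[Proof of Theorem~\ref{the:rational}~(i)]
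Since $G$ has no element of order $p$, the module $\IF_p$ is $\calfin$-projective. Hence $\cd_{\IF_p}G\le d$ by Theorem~\ref{the:modp}.

Put $X=B(Y;\IZ)^{\otimes(d+1)}$. This is a bounded complex of free abelian groups with finitely generated homology. The inclusion of $X_0=\IZ$ defines a class
\[
\epsilon\in\IH^0(G;X)=\Hom_{D(\IZ G)}(\IZ,X),
\]
and $X/X_0$ is a complex of proper modules. By the K\"unneth formula, $H_j(X/p)=0$ for $j\le d$. So $H^j(G;H_j(X/p))=0$ for every $j$, and therefore $\IH^0(G;X/p)=0$. It follows that $\IH^0(G;X)$ is $p$-divisible.

Let $X^*=\Hom_\IZ(X,\IZ)$. Evaluation on hyperhomology gives a commutative square
\[
\begin{CD}
\IH^0(G;X)@>>>\Hom\bigl(\IH_0(G;X^*),\IZ\bigr)\\
@VVV@VVV\\
\IH^0(G;X\otimes\IQ)@>>>\Hom\bigl(\IH_0(G;X^*),\IQ\bigr).
\end{CD}
\]
The upper map is zero, because its source is $p$-divisible. As a complex of abelian groups, $X$ is homotopy equivalent to a finite complex of finitely generated free groups. So $X\otimes\IQ\to\Hom(X^*,\IQ)$ is a quasi-isomorphism, and the lower map is bijective.

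Thus $\epsilon$ becomes zero in $D(\IQ G)$. Consequently $\IQ$ is a retract of $(X/X_0)[-1]\otimes\IQ$, which is a bounded complex of projective $\IQ G$-modules. So $\cd_\IQ G$ is finite, and Lemma~\ref{lem:bound} gives the stated bound.
\end{proof}

\subsection{Groups of type $\FP_\infty$}

Let $G$ be finitely generated, with word length $|g|$ and left invariant metric $|x^{-1}y|$. Let $E_*$ be the homogeneous bar resolution of $\IR$ over $\IR G$. So $E_m$ has the tuples $(x_0,\dots,x_m)\in G^{m+1}$ as an $\IR$-basis. For an integer $L\ge1$, call such a tuple \emph{$L$-short} if
\[
\sum_{i=1}^m|x_{i-1}^{-1}x_i|\le Lm .
\]
The construction in the next proof is in the spirit of Wall's resolutions for group extensions~\cite{Wal}.

\begin{lemma}\label{lem:resolution}
Let $G$ be of type $\FP_\infty$, and let $Y$ be as in Theorem~\ref{the:main}. Then there are an integer $L$, a free resolution $P$ of $\IR$ over $\IR G$ and a map of resolutions $\theta\colon P\to E$ whose image lies in the span of the $L$-short tuples.
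\end{lemma}

\begin{proof}
The complex $C_*(Y;\IR)$ is a bounded complex of projective $\IR G$-modules. Its homology modules are finite-dimensional, so they are of type $\FP_\infty$. Hence it is homotopy equivalent to a bounded complex of finitely generated projective modules (see~\cite{Bro}). The direct sum of this complex and its suspension has trivial finiteness obstruction. We obtain a complex $C$ of finitely generated free modules, in degrees $0,\dots,n$ say, with finite-dimensional homology and with a surjective chain map $\eta\colon C\to\IR$. Fix a basis of $C$.

Put $K=\ker\eta$ and $U=H_*(K)$. Then $U$ is finite-dimensional. Fix a homogeneous basis of $U$. Fix also $\IR$-linear chain maps $\iota\colon U\to K$ and $\pi\colon K\to U$ and a homotopy $h$ which exhibit $U$, with zero differential, as a deformation retract of $K$.

Let $P$ be any free resolution of $\IR$ with a chosen basis. For basis elements $q$ and $q'$, write $q\xrightarrow{g}q'$ if $gq'$ occurs in $\partial q$ with non-zero coefficient. The module $K\otimes P$ is the direct sum of the subspaces $g\cdot(K\otimes q)$. Let $P'$ be the free module $\bigoplus_{g,q}g\cdot(U\otimes q)$. Then $\iota$, $\pi$ and $h$ extend equivariantly and make $P'$ a deformation retract of $(K\otimes P,\partial_K)$. Regard $\partial_P$ as a perturbation of $\partial_K$. The homological perturbation lemma (see~\cite{Cra}) gives a differential on $P'$ and a homotopy equivalence $P'\to K\otimes P$, namely
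\[
\partial'=\sum_{j\ge0}\pm\pi\,\partial_P(h\,\partial_P)^j\iota
\qquad\text{and}\qquad
\iota'=\sum_{j\ge0}\pm(h\,\partial_P)^j\iota .
\]
The sums are finite on each element, since $\partial_P$ lowers the degree in $P$. The formula for $\partial'$ shows:
\begin{itemize}
\item[$(*)$] if $u\otimes q\xrightarrow{g}u'\otimes q'$ in $P'$, then there is a chain $q\xrightarrow{g_1}\cdots\xrightarrow{g_j}q'$ in $P$ with $g=g_1\cdots g_j$.
\end{itemize}
Let $T(P)$ be the mapping cone of the composite $P'\xrightarrow{\iota'}K\otimes P\to K\subseteq C$. It is a free resolution of $C/K=\IR$. Its basis consists of the basis of $C$ and of the elements $u\otimes q$, placed in degree $\deg u+\deg q+1$.

In degree $0$ the resolution $T(P)$ is $\eta\colon C_0\to\IR$. Its part in degrees $\le s+1$ depends only on the part of $P$ in degrees $\le s$. So the iterates $T^j(P)$ stabilize in each degree. From now on let $P$ denote their limit. It is a free resolution of $\IR$ with $T(P)=P$, and it has finitely many basis elements in each degree.

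Only finitely many arrows $q\xrightarrow{g}c$ end at a basis element $c$ of $C$, because such a $q$ has degree at most $n+1$. Choose an integer $a\ge1$ with $|g|\le a$ for all of them, and put $L=a(n+1)$. Define weights of basis elements recursively by
\[
w(c)=a\deg c,\qquad w(u\otimes q)=w(q)+L .
\]
Then $0\le w(q)\le L\deg q$ for every basis element $q$. We claim that every arrow $q\xrightarrow{g}q'$ satisfies $|g|\le w(q)-w(q')$. If the arrow ends in $C$, then the right-hand side is at least $a$. For the other arrows the claim follows from $(*)$ by induction on the degree.

Define $\theta$ on basis elements by $\theta(q)=\eta(q)\cdot(1)$ in degree $0$, and by $\theta(q)=\kappa(\theta(\partial q))$ in higher degrees, where $\kappa(x_0,\dots,x_j)=(1,x_0,\dots,x_j)$ is the standard contraction of $E$. This is a map of resolutions. By induction and the claim, $\theta(q)$ is a linear combination of tuples $(1,x_1,\dots,x_m)$ for which the sum of consecutive distances is at most $w(q)\le Lm$.
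\end{proof}

The next lemma is the vanishing principle mentioned in the introduction. Its proof uses the random partitions of Miller-Peng-Xu~\cite{MPX} and a volume estimate akin to Gromov's smoothing inequality~\cite{Gro}. Let $\Lambda_m=\bigwedge^{m+1}\IR G$ be the oriented chain complex of the full simplex on $G$. Its modules are proper, so it is a projective resolution of $\IR$ over $\IR G$.

\begin{lemma}\label{lem:short}
Let $G$ be finitely generated and let $L\ge1$ be an integer. For every sufficiently large $m$ there is a map of resolutions $\Phi\colon E\to\Lambda$ that vanishes on all $L$-short tuples of degree $m$.
\end{lemma}

\begin{proof}
We identify a tuple $(x_0,\dots,x_j)$ with the affine simplex spanned by the point masses $\delta_{x_i}$ in the space of finitely supported probability measures on $G$. For such a measure $\mu$, an element $c\in G$ and $\xi\in[0,m]^G$, put
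\[
f_c(\mu)=\sum_{x\in G}\mu(x)\,|x^{-1}c|,
\]
and call $\xi_c-f_c(\mu)$ the \emph{score} of $c$ at $\mu$. The maximal score is attained on a non-empty finite set. Let $\lambda_\xi(\mu)\in\IR G$ be the uniform probability measure on this set.

\medskip\noindent\emph{Step 1: Many equal scores are unlikely.}
Choose $b\ge2$ such that balls of radius $r$ in $G$ have at most $b^r$ elements. Let $D$ be the ball of radius $\rho=(2L+1)m+1$ around $1$. Let $\sigma=(x_0,\dots,x_m)$ be $L$-short with $x_0=1$. At each point of $\sigma$ the maximal score lies in $[-Lm,m]$, and the score of an element outside $D$ is less than $-Lm-1$. For $0\le\delta\le1$, let $A_{\sigma,\delta}$ be the set of those $\xi$ for which, at some point of $\sigma$, at least $m+1$ elements have a score within $\delta$ of the maximum. This is a closed set that depends only on the coordinates in $D$.

Let $\zeta_c$, $c\in G$, be independent exponential random variables of rate $\beta$, and put $\xi_c=\min\{\zeta_c,m\}$. We claim that
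\begin{equation}\label{eq:probability}
\Pr(A_{\sigma,0})\le b^\rho e^{-\beta m}+\frac{(L+1)m\,\beta^{m+1}L^m(m+1)^{(m+1)/2}}{m!}.
\end{equation}
The first term bounds the probability that $\zeta_c>m$ for some $c\in D$. So we may work with $\zeta$ in place of $\xi$.

Parametrize $\sigma$ by $\Delta=\{1\ge y_1\ge\dots\ge y_m\ge0\}$ via $\mu=\delta_{x_0}+\sum_iy_i(\delta_{x_i}-\delta_{x_{i-1}})$. The volume of $\Delta$ is $1/m!$. Each $f_c$ is affine in $y$, and $|\partial f_c/\partial y_i|\le\ell_i:=|x_{i-1}^{-1}x_i|$. For a subset $J\subseteq D$ with $m+1$ elements, consider the affine map
\[
\Psi_J\colon\Omega=[-Lm,m]\times\Delta\to\IR^J,\qquad(s,y)\mapsto\bigl(s+f_c(y)\bigr)_{c\in J}.
\]
By Hadamard's inequality and the inequality of the arithmetic and geometric means,
\[
|\det\Psi_J|\le(m+1)^{(m+1)/2}\,\ell_1\cdots\ell_m\le(m+1)^{(m+1)/2}L^m .
\]
If all elements of $J$ have maximal score at some point, then there is $(s,y)\in\Omega$ such that $(\zeta_c)_{c\in J}=\Psi_J(s,y)$ and $\zeta_c\le s+f_c(y)$ for all $c\in D\setminus J$. This has probability zero if $\det\Psi_J=0$. Otherwise we change variables by $\Psi_J$. The density of $\zeta_c$ at any real number $z$ is at most $\beta\Pr(\zeta_c>z)$, so the probability is at most
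\[
\beta^{m+1}|\det\Psi_J|\int_\Omega\prod_{c\in J}\Pr\bigl(\zeta_c>s+f_c(y)\bigr)\prod_{c\in D\setminus J}\Pr\bigl(\zeta_c\le s+f_c(y)\bigr)\,ds\,dy .
\]
For fixed $(s,y)$, the integrands belonging to different $J$ are probabilities of disjoint events. So their sum is at most $1$. Summing over $J$ proves~\eqref{eq:probability}.

\medskip\noindent\emph{Step 2: An invariant measure.}
Let $A_\delta$ be the union of the sets $A_{\sigma,\delta}$ over all $L$-short tuples $\sigma$ of degree $m$ with $x_0=1$. The number of these tuples is at most $\binom{Lm+m}{m}b^{Lm}\le(2b)^{(L+1)m}$. Also $|DD^{-1}|\le b^{2\rho}$. Both bounds, and $b^\rho$, are exponential in $m$, with rates that do not depend on $\beta$. First fix $\beta$ larger than the sum of these three rates. For this $\beta$, the second term of~\eqref{eq:probability} decays faster than any exponential. Hence $3\Pr(A_0)\,|DD^{-1}|<1$ for all large $m$. Fix such an $m$.

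By compactness $A_0=\bigcap_{\delta>0}A_\delta$, so the same inequality holds for $A_\delta$ with some $\delta>0$. Theorem~\ref{the:LLL} provides an invariant probability measure $\nu$ on $[0,m]^G$ such that $\nu$-almost every $\xi$ has the following property: at each point of each $L$-short tuple of degree $m$, at most $m$ elements have a score within $\delta$ of the maximum.

\medskip\noindent\emph{Step 3: The chain map.}
Each $f_c$ varies by at most $Lm$ on an $L$-short tuple of degree $m$. So there is an integer $N$ such that each $f_c$ varies by at most $\delta/2$ on every simplex of the $N$-fold barycentric subdivision of such a tuple. Define $\Phi_\xi\colon E\to\Lambda$, in all degrees, as the $N$-fold barycentric subdivision operator followed by
\[
(\mu_0,\dots,\mu_j)\mapsto\lambda_\xi(\mu_0)\wedge\dots\wedge\lambda_\xi(\mu_j).
\]
This is a chain map that preserves the augmentation, and $\Phi_{g\xi}(g\sigma)=g\Phi_\xi(\sigma)$. For fixed $\sigma$, the chain $\Phi_\xi(\sigma)$ is a Borel function of $\xi$ with finitely many values. Hence $\Phi=\int\Phi_\xi\,d\nu(\xi)$ is a map of resolutions over $\IR G$.

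Let $(\mu_0,\dots,\mu_m)$ be a simplex in the subdivision of an $L$-short tuple. An element with maximal score at some $\mu_i$ has a score within $\delta$ of the maximum at $\mu_0$. So, for almost every $\xi$, the $m+1$ vectors $\lambda_\xi(\mu_i)$ lie in a subspace of dimension at most $m$, and their exterior product is zero. Therefore $\Phi$ vanishes on $L$-short tuples of degree $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:rational}~(ii)]
Choose $L$ and $\theta$ by Lemma~\ref{lem:resolution}, and then $m$ and $\Phi$ by Lemma~\ref{lem:short}. The map of projective resolutions $\Phi\theta\colon P\to\Lambda$ is zero in degree $m$. It also induces an isomorphism on $H^m(G;M)$ for every $\IR G$-module $M$, so these groups vanish. A $\IQ G$-module $M$ is a direct summand of $M\otimes_\IQ\IR$. Hence $\cd_\IQ G<m$, and Lemma~\ref{lem:bound} gives the stated bound.
\end{proof}

\subsection{The Main Theorem}

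\begin{proof}[Proof of Theorem~\ref{the:main}]
Suppose that the finite subgroups of $G$ have order at most $b$. Then $G$ has no element of order $p$ for a prime $p>b$. So $\cd_\IQ G\le d$ by Theorem~\ref{the:rational}~(i).

Let $H\subseteq G$ be finite, put $W=W_GH$, and let $M$ be a $\calfin$-projective $\IZ W$-module. We claim that $M$ has projective dimension at most $d+1$.

Taking $H$-coinvariants of a projective resolution shows that $\cd_\IQ W\le\cd_\IQ N_GH\le d$. So $M\otimes\IQ$ has projective dimension at most $d$ over $\IQ W$, and at most $d+1$ over $\IZ W$.

The group $W$ acts properly on the $d$-dimensional complex $Y/H$. By Smith theory $H_*(Y/H;\IF_p)$ is finite for every prime $p$. By Theorem~\ref{the:modp}, the module $M/p$ has projective dimension at most $d$ over $\IF_pW$, and so at most $d+1$ over $\IZ W$. Now $M$ is a free abelian group, and $M\otimes\IQ/\IZ$ is the union of an increasing sequence of submodules whose successive quotients have the form $M/p$. By Auslander's lemma on filtered modules, it too has projective dimension at most $d+1$. The claim follows from the exact sequence
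\[
0\to M\to M\otimes\IQ\to M\otimes\IQ/\IZ\to0 .
\]

(i) If $G$ is torsion-free, apply the claim to $H=\{1\}$ and $M=\IZ$. The sharper bound then follows from Lemma~\ref{lem:bound}.

(ii) Apply Theorem~\ref{the:Lueck} with $n=d+1$ and $l=\lfloor\log_2b\rfloor$.

(iii) If $G$ is of type $\FP_\infty$, combine Theorem~\ref{the:rational}~(ii) with Theorem~\ref{the:Kropholler}. It remains to check that $G$ is of type $\FP_\infty$ when $Y/G$ is compact. In that case the modules $C_j(Y)$ are of type $\FP_\infty$. Let $K$ be the kernel of the augmentation $C_*(Y)\to\IZ$. If $G$ is of type $\FP_n$, then so is every $\IZ G$-module that is finitely generated over $\IZ$. So $K$ is quasi-isomorphic to a non-negative free complex that is finitely generated in degrees $\le n$. The cone of $K\to C_*(Y)$ then shows that $G$ is of type $\FP_{n+1}$. Every group is of type $\FP_0$, so induction completes the proof.
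\end{proof}

\subsection{The applications}

\begin{proof}[Proof of Theorem~\ref{the:periodic}]
By~\cite[Theorem~1.2]{AS} there is a spherical fibration over $BG$ whose total space has the homotopy type of a finite-dimensional $CW$-complex. The associated $G$-covering is a finite-dimensional free $G$-$CW$-complex with the homotopy type of a sphere. Apply Theorem~\ref{the:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:quotients}]
A model for $\eub G$ is also a model for $\eub N$. So $Y=\eub G/N$ is a finite-dimensional proper $Q$-$CW$-complex with finitely generated homology. If $G$ and $N$ are of type $\FP_\infty$, then so is $Q$~\cite[Proposition~2.7]{Bie}. All three assertions now follow from Theorem~\ref{the:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:center}]
The rank of a free abelian subgroup of $G$ is at most the dimension of $\eub G$. Choose a subgroup $N\cong\IZ^r$ of $Z$ with $r$ maximal. Then $Z/N$ is an abelian torsion group. By Theorem~\ref{the:quotients}~(iii) its finite subgroups have bounded order, so it is finite. Hence $Z$ is finitely generated. Now apply Theorem~\ref{the:quotients}~(iii) and~(ii) to the normal subgroup $Z$.
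\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:vcyc}]
Let $V\subseteq G$ be infinite and virtually cyclic. Then $W_GV$ acts properly on the $d$-dimensional complex $\eub G/V$. Since the real line is a model for $\eub V$, this complex is homotopy equivalent to a circle or to a point.

In case (i), let $V$ be maximal. Uniqueness gives $N_G[V]=N_GV$, and maximality implies that $W_GV$ is torsion-free. So $\cd W_GV\le d$ by Theorem~\ref{the:main}~(i), and $EW_GV$ has a model of dimension at most $\max\{3,d\}$. In case (ii), Theorem~\ref{the:main}~(ii) gives models for the spaces $\eub{W_GV}$ of uniformly bounded dimension.

In both cases use $\eub G$ as a model for $\eub{N_GV}$. The double mapping cylinder in~\eqref{eq:LW} then has dimension at most $\max\{d+1,\ \sup_V\dim\eub{W_GV}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:K}]
The map $H_n^G(EG;\bfK_R)\to H_n^G(\edub G;\bfK_R)$ is split injective by Bartels~\cite{Bar}. Together with~\eqref{eq:LW} and the Farrell-Jones Conjecture, this gives the decomposition, with
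\[
\mathcal N_n(C)=H_n^{N_GC}\bigl(EN_GC\times p_C^*EW_GC\to p_C^*EW_GC;\bfK_R\bigr).
\]
As in~\cite{LR}, the skeletal filtration of $EW_GC$ yields a spectral sequence whose coefficients are $H_j^C(EC\to\{\bullet\};\bfK_R)\cong\NK_j(R)\oplus\NK_j(R)$. The group $W_GC$ is torsion-free and acts freely on the $d$-dimensional complex $EG/C\simeq S^1$. So $\cd W_GC\le d-1$ by Theorem~\ref{the:main}~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:Burghelea}]
The group $W=Z_G(g)/\langle g\rangle$ acts freely on the $d$-dimensional complex $EG/\langle g\rangle\simeq S^1$. We apply Theorem~\ref{the:rational} with $t=1$.

(i) Suppose that $h\in Z_G(g)$ has order $p$ in $W$, and write $h^p=g^j$. If $p$ divided $j$, then $hg^{-j/p}$ would be a non-trivial element of finite order in $G$. So there are integers $a$ and $a'$ with $ap+a'j=1$, and $g=(g^ah^{a'})^p$. This contradicts the hypothesis. Hence $W$ has no element of order $p$.

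(ii) Let $\pi$ be a homomorphism from $Z_G(g)$ to a finite group with $\pi(g)\ne1$, and let $p$ be a prime that divides the order of $\pi(g)$. Then $g$ has no $p$-th root in $G_0=\pi^{-1}\langle\pi(g)\rangle$. By (i), $\cd_\IQ(G_0/\langle g\rangle)\le d-1$. This group has finite index in $W$, so the same bound holds for $W$.

(iii) Here $W$ is of type $\FP_\infty$ by~\cite[Proposition~2.7]{Bie}.

If every $g\ne1$ satisfies one of the three conditions, then the second sum in~\eqref{eq:Burghelea} vanishes for $n\ge d$. The formula for $HP_n(\IQ G)$ follows by passing to the limit along the periodicity operator.
\end{proof}

\end{document}
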